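\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Emb}{\mathrm{Emb}}
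\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\inte}{\mathrm{int}}
\newcommand{\hq}{/\!\!/}
\newcommand{\lra}{\longrightarrow}

\title{The cohomology of Torelli groups of simply-connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Torelli group of a manifold consists of the diffeomorphisms inducing the identity on integral homology. For every compact simply-connected manifold of dimension at least $6$, we prove that the rational homology groups of its classifying space are iterated extensions of algebraic representations, and that this classifying space is nilpotent. We also give a criterion for these representations to be algebraic which only has to be checked after a connected sum. It applies to all $(n-1)$-connected $2n$-manifolds with a disc fixed, in particular to $\#^g S^n\times S^n$ in every genus.
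\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact simply-connected smooth manifold of dimension $d$, possibly with boundary. Write $\Diff_\partial(M)$ for the topological group of orientation-preserving diffeomorphisms which are the identity near $\partial M$. The action on homology is a homomorphism
\[\Diff_\partial(M)\lra \Aut(H_*(M;\bZ)),\]
with image $G_M$ and kernel the \emph{Torelli group} $\Tor_\partial(M)$. The group $G_M$ acts on $B\Tor_\partial(M)$. Let $\GG_M$ be the Zariski closure of the image of $G_M$ in $\GL(H_*(M;\bQ))$. A representation of $G_M$ over $\bQ$ is \emph{algebraic} if it is a union of finite-dimensional representations restricted from $\GG_M$. For closed $M$ we write $M^\circ$ for the complement of an open disc; then $G_{M^\circ}=G_M$.

Kupers and Randal-Williams \cite{KRW} proved that $H^i(B\Tor_\partial(W_g^\circ);\bQ)$ is algebraic for $W_g=\#^gS^n\times S^n$ with $2n\geq 6$ and $g\geq 2$. For $g=1$ and $n$ odd they obtained only a filtration with algebraic quotients. Since then, Berglund and Zeman \cite{BZ} have proved the analogue for homotopy automorphisms of any simply-connected finite complex, Berglund and Stoll \cite{BS} have constructed algebraic models for block diffeomorphisms of a large class of simply-connected manifolds, and Gaifullin \cite{Ga} has proved algebraicity for surfaces in a stable range. Homotopy automorphisms and block diffeomorphisms do not control the diffeomorphism group in all degrees. Our first result concerns the diffeomorphism group itself, for an arbitrary $M$. Its last clause uses the condition
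\begin{equation}\label{F}\tag{F}
\text{$d$ is even, or $M$ is spin and $d\neq 7$.}
\end{equation}

\begin{atheorem}\label{thm:A}
Let $M$ be compact and simply-connected, of dimension $d\geq 6$. Then each $H_i(B\Tor_\partial(M);\bQ)$ has a finite filtration by $G_M$-subrepresentations whose quotients are algebraic. If \eqref{F} holds, it is finite-dimensional.
\end{atheorem}

Call a closed manifold $M$ \emph{rigid} if the finite-dimensional algebraic representations of $G_M$ are closed under extensions. This holds when the reductive quotient of $\GG_M$ has semisimple identity component with all $\bQ$-simple factors of real rank at least $2$ (Proposition \ref{prop:rigid}). For rigid $M$ satisfying \eqref{F}, Theorem \ref{thm:A} says that the rational cohomology of $B\Tor_\partial(M)$ and of $B\Tor_\partial(M^\circ)$ is algebraic. Rigidity fails for groups such as $\mathrm{SL}_2(\bZ)$, where modular forms give non-algebraic extensions. Our second result excludes such extensions whenever rigidity can be achieved by stabilising.

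\begin{atheorem}\label{thm:B}
Let $M$ be closed and simply-connected, of dimension $d\geq 6$, and satisfy \eqref{F}. Suppose that $M\#P$ is rigid for some closed $2$-connected manifold $P$. Then the $H^i(B\Tor_\partial(M^\circ);\bQ)$ are algebraic representations of $G_M$.
\end{atheorem}

\begin{acorollary}\label{cor:C}
Let $d\geq 6$ and $d\neq 7$. The $G_M$-representations $H^i(B\Tor_\partial(M^\circ);\bQ)$ are algebraic if the closed $d$-manifold $M$ is
\begin{enumerate}[\indent (i)]
\item $c$-connected with $c\geq 2$ and $d\leq 3c+2$, for instance $W_g$ for any $g$,
\item a connected sum of manifolds $S^k\times S^{d-k}$ with $3\leq k\leq d-3$, or
\item a smooth complete intersection in a complex projective space.
\end{enumerate}
\end{acorollary}

\begin{remark}
Part (i) settles the case $g=1$, $n$ odd, left open in \cite{KRW}. It also gives a proof for $g=2$, $n$ even, which does not need extensions to split. This matters because $\mathbf{SO}_{2,2}$ is isogenous to $\mathbf{SL}_2\times\mathbf{SL}_2$, so modular forms give non-split extensions there too. Outside the situations described above we obtain only the filtration of Theorem \ref{thm:A}, and we do not know whether it is ever needed.
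\end{remark}

The proof of Theorem \ref{thm:A} also extends the second main theorem of \cite{KRW} from $W_g^\circ$ to all simply-connected manifolds.

\begin{atheorem}\label{thm:D}
If $M$ is compact and simply-connected, of dimension $d\geq 6$, then $B\Tor_\partial(M)$ is a nilpotent space.
\end{atheorem}

As in \cite{KRW} we use embedding calculus and equivariant Serre classes. The convergence theorem does not apply to self-embeddings of $M^\circ$ when $H_2(M;\bZ)\neq0$. We show that a family of diffeomorphisms which a high stage of the tower fails to detect can be supported near a $2$-skeleton, and we analyse such families by moving the $2$-skeleton into another manifold. Cutting along a $2$-skeleton is an idea used by Bustamante, Krannich and Kupers \cite{BKK}, and it underlies the tangential $2$-type invariance theorem of Krannich and Kupers \cite{KK}. What we add is control of the action of the mapping class group, which does not fix the skeleton. For Theorem \ref{thm:B} we reconstruct the Torelli space of $M^\circ$ from a diagram of spaces on which the larger group $G_{M\#P}$ acts, and apply a version for diagrams of the theorem of Sullivan \cite{Su} and Wilkerson \cite{Wi} that rational homotopy automorphisms form an algebraic group (compare \cite{ES,BZ}).

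\section{Algebraicity}\label{sec:alg}

Throughout this section $\Lambda$ is a group acting on a finitely generated abelian group $H$. We write $I$ for the kernel of the action and $\GG$ for the Zariski closure of the image of $\Lambda$ in $\GL(H\otimes\bQ)$. Algebraic groups are linear and defined over $\bQ$. Homology is integral unless we say otherwise.

\subsection{Some representation theory}

Algebraic representations of $\Lambda$ are defined using $\GG$, as in the introduction. Following \cite{KRW}, a representation is \emph{$gr$-algebraic} if it has a finite filtration with algebraic quotients; unlike there, we allow infinite dimension. By Zariski density, a $\Lambda$-invariant subspace of a representation of $\GG$ is $\GG$-invariant. Hence $gr$-algebraic representations are closed under subrepresentations, quotients, extensions and tensor products, and the finite-dimensional ones under duals.

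Given an algebraic group $\EE$ and a homomorphism $\rho\colon\Lambda\to\EE(\bQ)$, let $\GG_\rho$ be the Zariski closure of the image of $\Lambda$ in $\GG\times\EE$. Let $\KK_\rho$ be the kernel of the surjection $\GG_\rho\to\GG$.

\begin{lemma}\label{lem:kernel}
A finite-dimensional representation of $\GG_\rho$ is algebraic as a $\Lambda$-representation if and only if $\KK_\rho$ acts trivially. It is $gr$-algebraic if and only if $\KK_\rho$ acts unipotently.
\end{lemma}

\begin{proof}
Two actions of $\GG_\rho$ which agree on $\Lambda$ are equal. This gives the first claim and the forward implication of the second. For the converse, filter by iterated invariants of the normal subgroup $\KK_\rho$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Suppose that the image of $\Lambda$ in $\GG(\bQ)$ is arithmetic and the kernel of $\Lambda\to\GG(\bQ)$ is finite. Let $\mathbf U$ be the unipotent radical of $\GG$ and $\mathbf L=\GG/\mathbf U$. Suppose that the identity component of $\mathbf L$ is semisimple (possibly trivial), and that each of its almost $\bQ$-simple factors has real rank at least $2$. Then every finite-dimensional $gr$-algebraic representation $\rho$ of $\Lambda$ is algebraic.
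\end{proposition}

\begin{proof}
The finite kernel acts unipotently, hence trivially, so we may assume $\Lambda\subset\GG(\bQ)$. The group $\Lambda_u=\Lambda\cap\mathbf U(\bQ)$ has Malcev completion $\mathbf U(\bQ)$, and $\Lambda/\Lambda_u$ is arithmetic in $\mathbf L$ \cite{BoD}. An irreducible lattice of real rank at least $2$ has vanishing $H^1$ with coefficients in any finite-dimensional representation in characteristic zero \cite[IX.6]{Ma}. By the Hochschild--Serre spectral sequence and transfer, the same holds for $\Lambda/\Lambda_u$.

Since $\KK_\rho$ is unipotent, so is the preimage of $\mathbf U$ in $\GG_\rho$. The map from $\Lambda_u$ to this preimage therefore extends to $\mathbf U$. Its image $\mathbf U'$ is the closure of $\Lambda_u$, so is normal in $\GG_\rho$, and $\GG_\rho/\mathbf U'$ is an extension of $\mathbf L$ by $\KK_\rho$. Dividing further by $[\KK_\rho,\KK_\rho]$ and using a Levi decomposition gives $\KK_\rho^{\rm ab}\rtimes\mathbf L$. In this group $\Lambda/\Lambda_u$ is Zariski dense, and is the graph of a $1$-cocycle. The cocycle is a coboundary, so its graph lies in a conjugate of $\mathbf L$. Thus $\KK_\rho^{\rm ab}=0$, and so $\KK_\rho$ is trivial.
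\end{proof}

\subsection{Tame groups}

We keep track of algebraicity and nilpotence at the same time.

\begin{definition}
A $\bZ[\Lambda]$-module $A$ is \emph{tame} if $I$ acts nilpotently on $A$ and $A\otimes\bQ$ is $gr$-algebraic. A group on which $\Lambda$ acts is \emph{tame} if it has a finite subnormal series of invariant subgroups whose quotients are tame modules. It is \emph{finitely tame} if these quotients can also be taken to be finitely generated as abelian groups. We say \emph{$H$-tame} when $H$ needs to be specified.
\end{definition}

\begin{lemma}\label{lem:tame}\leavevmode
\begin{enumerate}[\indent (a)]
\item Tame groups, and finitely tame groups, are closed under invariant subgroups, quotients and extensions.
\item Finitely tame modules are closed under $\otimes$, $\mathrm{Tor}^\bZ_1$, $\Hom$, $\mathrm{Ext}_\bZ^1$ and $H_p(K(-,n))$.
\item If $\Lambda$ acts up to homotopy on a simply-connected space whose homology groups are finitely tame, then its homotopy groups are finitely tame.
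\end{enumerate}
\end{lemma}

\begin{proof}
For (a), intersect, project or concatenate the series. After rationalising, the operations in (b) give zero or are made from duals, tensor products and summands. The four bifunctors preserve nilpotence by the long exact sequences for filtrations of the two variables. For Eilenberg--Mac\,Lane spaces see \cite[\S2.2]{KRW}. Thus finitely tame modules form an equivariant Serre class in the sense of \cite[\S2.2]{KRW}, where (c) is proved for any such class.
\end{proof}

\subsection{Nilpotent spaces}\label{sec:tower}

Let $Y$ be a connected nilpotent space. Refine its Postnikov tower using the lower central series of $\pi_1(Y)$, and the filtration of each higher homotopy group by powers of the augmentation ideal of $\bZ[\pi_1(Y)]$. This gives a tower
\[\cdots\lra Y_s\lra Y_{s-1}\lra\cdots\lra Y_0=*\]
of principal fibrations with fibres $K(A_s,n_s)$ \cite[II.2]{HMR}. We call the $A_s$ the \emph{layers} of $Y$; they do not depend on a basepoint. The map $Y\to Y_s$ is the universal map to a connected $n_s$-truncated space in which the corresponding term of the filtration of $\pi_{n_s}$ vanishes. So the tower is functorial, provided that we allow trivial layers. It commutes with rationalisation. For a simple space it is the Postnikov tower.

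\begin{lemma}\label{lem:cover}
Let $X$ be a connected space with $\pi_1(X)=\Lambda$, and let $T$ be the covering space with fundamental group $I$. Suppose that $I$, with the conjugation action, and the $\pi_i(X)$ for $i\geq2$ are tame. Then $T$ is nilpotent, its layers are tame, and the $H_i(T;\bQ)$ are $gr$-algebraic. If the given groups are finitely tame, then so are the layers, and the $H_i(T;\bQ)$ are finite-dimensional.
\end{lemma}

\begin{proof}
Refine the series of $I$ until $I$ acts trivially on its quotients. It is then a central series, so $I$ is nilpotent, and hence so is $T$. The layers are equivariant subquotients of the homotopy groups, so are tame. The group $\Lambda/I$ acts on the tower of $T$, and the Serre spectral sequences
\[H_p(T_{s-1};\bQ)\otimes H_q(K(A_s,n_s);\bQ)\Longrightarrow H_{p+q}(T_s;\bQ)\]
are equivariant. Since $H_*(K(A_s,n_s);\bQ)$ consists of symmetric or exterior powers of $A_s\otimes\bQ$, the remaining claims follow by induction on $s$.
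\end{proof}

\section{Spaces of embeddings}\label{sec:emb}

\subsection{Presheaves}

Call a topologically enriched category $\cC$ \emph{of finite type} if it has finitely many objects and its morphism spaces have finitely generated homology in each degree. Fix such a category. We work in the $\infty$-category of presheaves of spaces on $\cC$, so $\Map$ and $\Aut$ are derived. Truncation and rationalisation are applied objectwise.

For a presheaf $X$ of spaces and a presheaf $A$ of abelian groups, put $H^m(X;A)=\pi_0\Map(X,K(A,m))$. The bar resolution of $X$ gives a natural first-quadrant spectral sequence
\begin{equation}\label{eq:bar}
\prod_{c_0,\ldots,c_p}H^q\big(\cC(c_0,c_1)\times\cdots\times\cC(c_{p-1},c_p)\times X(c_p);A(c_0)\big)\Longrightarrow H^{p+q}(X;A),
\end{equation}
in which the products are finite.

If the values of $Y$ are connected, nilpotent and $n$-truncated, then Section \ref{sec:tower} gives a finite tower of presheaves $Y_s$, with presheaves of layers $A_s$. Maps to $Y_{s-1}$ with fibres $K(A_s,n_s)$, together with an identification of the fibrewise homotopy group with $A_s$, are classified by $K(A_s,n_s+1)$ \cite[\S7.2.2]{Lu}. So $Y_s$ is the fibre of a map $k_s\colon Y_{s-1}\to K(A_s,n_s+1)$. By functoriality of the tower, $\Aut(Y_s)$ is the automorphism group of the map $Y_s\to Y_{s-1}$. Therefore
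\begin{equation}\label{eq:stab}
B\Aut(Y_s)\simeq\Big(\Map\big(Y_{s-1},K(A_s,n_s+1)\big)\hq\big(\Aut(Y_{s-1})\times\Aut(A_s)\big)\Big)_{k_s},
\end{equation}
where the subscript denotes a path component. In other words, $\Aut(Y_s)$ is the homotopy stabiliser of $k_s$.

\begin{lemma}\label{lem:map}
Let $\Lambda$ act on presheaves $X$ and $Y$, and let $f\colon X\to Y$ be equivariant. Suppose that the $H_i(X(c))$ are finitely tame, and that the $Y(c)$ are connected and simple with finitely tame homotopy groups. Then $\pi_i(\Map(X,\tau_{\leq n}Y),f)$ is finitely tame for all $i\geq1$ and all $n$.
\end{lemma}

\begin{proof}
By \eqref{eq:bar}, the K\"unneth and universal coefficient theorems, and Lemma \ref{lem:tame}, the groups $H^m(X;\pi_nY)$ are finitely tame. Now use induction on $n$ and the equivariant exact sequences
\[H^{n-i}(X;\pi_nY)\lra\pi_i\Map(X,\tau_{\leq n}Y)\lra\pi_i\Map(X,\tau_{\leq n-1}Y).\qedhere\]
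\end{proof}

The second half of the next lemma is an equivariant form of an argument of Dror and Zabrodsky \cite{DZ}.

\begin{lemma}\label{lem:aut}
Let $\Lambda$ act on a presheaf $Y$ whose values are connected and simple, with finitely tame homology and homotopy groups. Let $\Lambda$ act on $\Aut(\tau_{\leq n}Y)$ by conjugation. Then $\pi_i\Aut(\tau_{\leq n}Y)$ is finitely tame for $i\geq1$, and so is the image of $I$ in $\pi_0\Aut(\tau_{\leq n}Y)$.
\end{lemma}

\begin{proof}
For $i\geq1$ apply Lemma \ref{lem:map} to $\Map(\tau_{\leq n}Y,\tau_{\leq n}Y)\simeq\Map(Y,\tau_{\leq n}Y)$. For $i=0$ we use induction on $n$. Put $A=\pi_nY$. From \eqref{eq:stab} we get an equivariant exact sequence
\[H^n(\tau_{\leq n-1}Y;A)\lra\pi_0\Aut(\tau_{\leq n}Y)\lra\pi_0\Aut(\tau_{\leq n-1}Y)\times\Aut(A).\]
The first group injects into $H^n(Y;A)$, because $Y\to\tau_{\leq n-1}Y$ is $n$-connected, and so is finitely tame. It remains to treat the image of $I$ in $\Aut(A)$. Put $B=\bigoplus_cA(c)$ and $B_j=\mathfrak a^jB$, where $\mathfrak a\subset\bZ[I]$ is the augmentation ideal. The $B_j$ are $\Lambda$-invariant and eventually zero. Let $F_j$ consist of those $g$ in the image of $I$ with $(g-1)B\subset B_j$. Then $F_1$ is the whole image, and $g\mapsto g-1$ is an equivariant injective homomorphism $F_j/F_{j+1}\to\Hom(B,B_j/B_{j+1})$. The target is finitely tame.
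\end{proof}

\subsection{Recollection of embedding calculus}\label{sec:calc}

From now on $d\geq6$, and manifolds and codimension zero embeddings are oriented. Fix a closed $(d-1)$-manifold $\Sigma$, possibly empty. Let $\cD_k$ be the category with objects $(\Sigma\times[0,1))\sqcup\coprod_j\bR^d$ for $0\leq j\leq k$, and with morphisms the embeddings which are the identity near $\Sigma$. It is of finite type, and the collar $c_\varnothing=\Sigma\times[0,1)$ is an initial object up to homotopy.

A $d$-manifold $U$ with boundary $\Sigma$ gives a presheaf $E_U=\Emb_\Sigma(-,U)$ on $\cD_k$. Its value on the $j$th object is naturally equivalent to the space of ordered configurations of $j$ points in the interior of $U$, each with an oriented frame. If $W$ is a compact manifold obtained by attaching handles to a collar on $\Sigma$, we form $E_W$ after deleting $\partial W\setminus\Sigma$. This deletion does not change the homotopy type of embedding spaces.

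Suppose that all handles of $W$ have index at most $d-3$, and that $\partial V=\Sigma$. The convergence theorem of Goodwillie, Klein and Weiss \cite{GK}, \cite[Corollary 2.5]{GW}, in the model of \cite[\S\S8--9]{BW}, says that
\begin{equation}\label{eq:conv}
\Emb_\Sigma(W,V)\lra\Map(E_W,E_V)\quad\text{is $(k-d+1)$-connected.}
\end{equation}
These references do not use orientations. Our presheaves are their presheaves equipped with a map to the set-valued presheaf of orientations, so \eqref{eq:conv} is the restriction of their statement to a union of components.

\begin{lemma}\label{lem:finite}
For each $W$ and $k$ there is an integer $b$ such that, for every presheaf $Y$ on $\cD_k$ and every $n$, the map $\Map(E_W,Y)\to\Map(E_W,\tau_{\leq n}Y)$ is $(n-b)$-connected.
\end{lemma}

\begin{proof}
It suffices to build $E_W$ from representable presheaves by finite homotopy colimits. We use Weiss's handle induction \cite[\S5]{We}. If $C_0,\ldots,C_k$ are disjoint closed subsets of $W$ missing $\Sigma$, then any configuration of at most $k$ points avoids one of them. So $E_W$ is the homotopy colimit of the $E_{W\setminus C_S}$ over non-empty $S\subset\{0,\ldots,k\}$, where $C_S=\bigcup_{s\in S}C_s$. If the largest index of a handle is $q>0$, let the $C_s$ be parallel cocores of a $q$-handle. Then each $W\setminus C_S$ has fewer $q$-handles and none of larger index. If there are only $0$-handles, and more than $k$ of them, let the $C_s$ be some of these. In the remaining case $E_W$ is representable.
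\end{proof}

\subsection{Homotopy and homology groups of configuration spaces}

\begin{lemma}\label{lem:conf}
Let $\Lambda$ act by orientation-preserving diffeomorphisms on $U$, fixing a neighbourhood of $\Sigma$, and suppose that the $H_i(U)$ are finitely tame. Then the $H_i(E_U(c))$ are finitely tame. If $U$ is simply-connected, then $E_U(c)$ is connected and simple, and its homotopy groups are finitely tame.
\end{lemma}

\begin{proof}
Replace $U$ by its interior. By the K\"unneth theorem and Poincar\'e duality, the compactly supported cohomology groups $H^*_c(U^j)$ are finitely tame. Filter $U^j$ by the number of distinct coordinates. The strata are disjoint unions of ordered configuration spaces $\Conf_l(U)$ with $l<j$, and the open stratum $\Conf_j(U)$. By induction on $j$ and the long exact sequences in compactly supported cohomology, $H_c^*(\Conf_j(U))$ is finitely tame. By duality, so is $H_*(\Conf_j(U))$.

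Up to equivalence, $E_U(c)$ is a $\Lambda$-equivariant principal $\GL_d^+(\bR)^j$-bundle over $\Conf_j(U)$, so the Serre spectral sequence gives the first claim. If $U$ is simply-connected then so is $\Conf_j(U)$, and its homotopy groups are finitely tame by Lemma \ref{lem:tame}(c). The total space is simple, since its fundamental group is generated by orbits of loops in the structure group. The long exact sequence of the bundle finishes the proof.
\end{proof}

Combining \eqref{eq:conv} with Lemmas \ref{lem:finite}, \ref{lem:map} and \ref{lem:conf} gives the following.

\begin{corollary}\label{cor:emb}
Let $V$ be compact and simply-connected, and let $W\subset V$ be obtained from a collar on $\partial V$ by attaching handles of index at most $d-3$. Let $\Lambda$ act on $V$ through elements of $\Diff_\partial(V)$ preserving $W$ setwise. If $H_*(V)$ and $H_*(W)$ are finitely tame, then so is $\pi_i(\Emb_{\partial V}(W,V),\mathrm{inc})$ for $i\geq1$, with the conjugation action.
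\end{corollary}

\section{Diffeomorphisms supported near a $2$-skeleton}\label{sec:skel}

Let $M$ be compact and simply-connected, and put $\Gamma_M=\pi_0\Diff_\partial(M)$. The goal of this section is Proposition \ref{prop:skel}.

\subsection{Thickened $2$-skeleta}

\begin{lemma}\label{lem:handles}
Let $X$ be a compact simply-connected $d$-manifold and $N\subset\inte X$ a compact codimension zero submanifold. Suppose that $N$ and $\partial N$ are simply-connected and that $H_2(N)\to H_2(X)$ is onto. Then $W=X\setminus\inte N$ is simply-connected, and is obtained from a collar on $\partial X$ by attaching handles of index at most $d-3$.
\end{lemma}

\begin{proof}
The first claim follows from van Kampen's theorem. By excision and the Hurewicz theorem, $(W,\partial N)$ is $2$-connected. As $2\leq d-4$, Wall's theorem \cite[Theorem 3]{Wa} gives a handle decomposition of $W$ relative to $\partial N$ without handles of index at most $2$. Take the dual decomposition.
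\end{proof}

Choose a surjection $q_0\colon\bZ^s\to H_2(M)$ with $s\geq1$. Put $r=2s$ and $q=(q_0,0)\colon\bZ^r\to H_2(M)$. Let $N\subset\inte M$ be a disc with $r$ two-handles attached, embedded so that the inclusion induces $q$ on $H_2(N)=\bZ^r$. Write $w=w_2\circ q\colon\bZ^r\to\bZ/2$ for the second Stiefel--Whitney class of $N$.

\begin{lemma}\label{lem:N}\leavevmode
\begin{enumerate}[\indent (a)]
\item Two embeddings of $N$ into the interior of a simply-connected $d$-manifold $X$ which agree on $H_2$ are isotopic.
\item Every $A\in\GL_r(\bZ)$ with $wA=w$ is induced by an orientation-preserving diffeomorphism of $N$, not required to fix the boundary.
\item For every automorphism $f$ of $H_2(M)$ there is an $A\in\GL_r(\bZ)$ with $qA=fq$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), first make the embeddings agree on the $0$-handle $D$. Since $\pi_2(X\setminus\inte D)\cong H_2(X)$, corresponding cores are homotopic relative to their boundaries. As $d\geq6$, the cores are isotopic by general position. Their framings then agree up to homotopy because $\pi_2SO(d-2)=0$.

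For (b), embed the $0$-handle in $\inte N$, and embed the cores disjointly so as to induce $A$. The obstructions to extending the framings lie in $\pi_1SO(d-2)=\bZ/2$, and vanish because $wA=w$. The complement of the resulting embedding $N\to\inte N$ is a simply-connected $h$-cobordism of dimension $d\geq 6$. It is a product, so the embedding is isotopic to a diffeomorphism.

For (c), both $q_0$ and $fq_0$ are onto, so each factors through the other. Block column operations therefore take $(q_0,0)$ successively to $(q_0,fq_0)$, $(0,fq_0)$ and $(fq_0,0)$.
\end{proof}

Part (a) and isotopy extension have the following consequence.

\begin{lemma}\label{lem:central}
Let $N\subset\inte X$, with $X$ compact and simply-connected. An element of $\Diff_\partial(X)$ acting trivially on $H_2(X)$ acts trivially, by conjugation, on the image of $\pi_i\Diff_\partial(N)\to\pi_i\Diff_\partial(X)$ for all $i\geq0$. This image is abelian also for $i=0$.
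\end{lemma}

\begin{proof}
Such an element is isotopic to one fixing $N$ pointwise, which commutes with $\Diff_\partial(N)$. For the last claim, note that $\Diff_\partial(N)$ acts trivially on $H_2(X)$, since $2$-cycles can be moved off $N$.
\end{proof}

We next embed $N$ in a second manifold. Represent a basis of $\ker(w)$ by disjoint embedded $2$-spheres in $\partial N$. Their normal bundles are trivial, so we may attach $3$-handles along them. Let $Q$ be the double of the result. It is closed and simply-connected, and $H_2(N)\to H_2(Q)$ is onto with kernel $\ker(w)$. If $M$ is spin then the manifold being doubled is a disc, by the $h$-cobordism theorem, so $Q=S^d$.

Suppose that \eqref{F} holds. Then $\pi_i\Diff(Q)$ is finitely generated for $i\geq1$. For even $d$ this is \cite[Theorem A]{BKK}, and for $Q=S^d$ with $d\neq7$ it follows from the corresponding statement for $\Diff_\partial(D^d)$ in \cite[Theorem A]{Ku}. Abelian subgroups of $\pi_0\Diff(Q)$ are also finitely generated, since this group is commensurable up to finite kernel with an arithmetic group (\cite[Theorem 13.3]{Su}; see \cite[\S2.1]{BKK}).

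\subsection{The action of the mapping class group}

Let $S_i$ denote the image of $\pi_i\Diff_\partial(N)\to\pi_i\Diff_\partial(M)$.

\begin{proposition}\label{prop:skel}
For all $i\geq0$, the subgroup $S_i$ is $\Gamma_M$-invariant and $H_*(M)$-tame. If \eqref{F} holds, it is finitely tame.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the discrete group of pairs $(\phi,\chi)\in\Diff_\partial(M)\times\Diff(Q)$ such that $\phi$ and $\chi$ preserve $N$ and agree on it, and $\chi$ is isotopic to the identity. We claim that $\Lambda$ maps onto
\[\{([\phi],A)\in\Gamma_M\times\GL_r(\bZ)\mid qA=\phi_*q\}.\]
Given such a pair we have $wA=w$, so $A$ is induced by a diffeomorphism $\psi$ of $N$. By Lemma \ref{lem:N}(a) and isotopy extension, we may isotope $\phi$ until $\phi|_N=\psi$. The embeddings $\mathrm{inc}$ and $\mathrm{inc}\circ\psi$ of $N$ into $Q$ also agree on $H_2$, so $\psi$ extends to a diffeomorphism $\chi$ isotopic to the identity. This proves the claim. By Lemma \ref{lem:N}(c), the map $\Lambda\to\Gamma_M$ is onto. In particular $S_i$ is invariant.

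We first prove tameness with respect to the $\Lambda$-module $H_2(N)$. Put $W'=Q\setminus\inte N$. Isotopy extension gives a $\Lambda$-equivariant exact sequence
\[\pi_{i+1}(\Emb(W',Q),\mathrm{inc})\lra\pi_i\Diff_\partial(N)\lra\pi_i\Diff(Q).\]
The action of $\Lambda$ on $H_*(Q)$ is trivial, and $H_*(Q,W')\cong H^{d-*}(N)$. So $H_*(Q)$ and $H_*(W')$ are finitely $H_2(N)$-tame. By Lemma \ref{lem:handles} and Corollary \ref{cor:emb}, so is the first term. The image of the second map has trivial $\Lambda$-action, is abelian by Lemma \ref{lem:central}, and is finitely generated if \eqref{F} holds. Hence $\pi_i\Diff_\partial(N)$ and its quotient $S_i$ are $H_2(N)$-tame, and finitely so under \eqref{F}.

It remains to replace $H_2(N)$ by $H_*(M)$. The Torelli group of $M$ acts trivially on $S_i$ by Lemma \ref{lem:central}. So it suffices to show the following: if $U$ is a finite-dimensional representation of $\Lambda$ which factors through $\Gamma_M$ and is algebraic with respect to $H_2(N)$, then it is algebraic with respect to $H_*(M)$.

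Let $\rho\colon\Lambda\to\GL_r(\bQ)$ be the action on $H_2(N;\bQ)$, and form $\KK_\rho\subset\GG_\rho\subset\GG_M\times\GL_r$. Then $U$ is a representation of $\GG_\rho$, and $\KK_\rho$ is contained in
\[\mathbf J=\{A\in\GL_r\mid q_\bQ A=q_\bQ,\ \det A=\pm1\}.\]
By the claim, each element of $J=\{A\in\GL_r(\bZ)\mid qA=q\}$ is realised by a pair $(\phi,\chi)$ with $\phi$ isotopic to the identity. So $J$ lies in $\KK_\rho$ and acts trivially on $U$. Moreover $J$ is Zariski dense in $\mathbf J$. Indeed, the identity component of $\mathbf J$ is generated by the one-parameter groups
\[x\longmapsto x+t\,\xi(x)\,l,\qquad l\in\ker(q),\quad\xi\in\Hom(\bZ^r,\bZ),\quad\xi(l)=0,\]
whose elements with $t\in\bZ$ lie in $J$. The other component contains the element of $J$ which negates the last basis vector. Thus $\KK_\rho$ acts trivially on $U$, and Lemma \ref{lem:kernel} applies.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:D}}

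Both theorems follow by applying Lemma \ref{lem:cover} to $B\Diff_\partial(M)$, using the next result.

\begin{theorem}\label{thm:pi}
Let $M$ be compact and simply-connected, of dimension $d\geq6$. For all $i\geq0$, the group $\pi_i\Tor_\partial(M)$ is $H_*(M)$-tame for the conjugation action of $\Gamma_M$. If \eqref{F} holds, it is finitely tame.
\end{theorem}

\begin{proof}
Put $W=M\setminus\inte N$ and $\Sigma=\partial M$, and consider presheaves on $\cD_k$. By Lemma \ref{lem:handles}, \eqref{eq:conv} and Lemma \ref{lem:finite}, we may choose $k$ and then $n$ so that the lower map in the homotopy commutative square
\[\begin{array}{ccc}
\Diff_\partial(M)&\lra&\Aut(\tau_{\leq n}E_M)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\Emb_\Sigma(W,M)&\lra&\Map(E_W,\tau_{\leq n}E_M)
\end{array}\]
is injective on $\pi_i$. The vertical maps are given by restriction to $W$. By isotopy extension, the fibre of the left one is $\Diff_\partial(N)$. So the kernel of
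\[\pi_i\Tor_\partial(M)\lra\pi_i\Aut(\tau_{\leq n}E_M)\]
is contained in $S_i$. This homomorphism is $\Gamma_M$-equivariant, even though the square is not. Its kernel is therefore an invariant subgroup of $S_i$, to which Proposition \ref{prop:skel} applies. Its image is finitely tame by Lemmas \ref{lem:conf} and \ref{lem:aut}. Lemma \ref{lem:tame}(a) finishes the proof.
\end{proof}

\section{Automorphisms of rational presheaves}

Spectral sequences cannot decide whether an extension of algebraic representations is algebraic. For Theorem \ref{thm:B} we use the following result instead.

\begin{theorem}\label{thm:SW}
Let $\cC$ be of finite type. Let $Y$ be a presheaf on $\cC$ whose values are connected, nilpotent, rational and $n$-truncated, with finite-dimensional layers. Then there is an algebraic group $\EE(Y)$ with $\EE(Y)(\bQ)=\pi_0\Aut(Y)$ and the following properties.
\begin{enumerate}[\indent (a)]
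\item The actions on the $H^i(Y(c);\bQ)$ and on the layers $A_s(c)$ come from representations of $\EE(Y)$.
\item The kernel of the action of $\EE(Y)$ on $\bigoplus_{s,c}A_s(c)$ is unipotent.
\item Restriction along a functor $u\colon\cC'\to\cC$ between categories of finite type comes from a homomorphism $\EE(Y)\to\EE(u^*Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $R$ range over commutative $\bQ$-algebras. A \emph{vector group} is a functor $R\mapsto U\otimes R$ with $U$ finite-dimensional. We use two facts.

First, natural homomorphisms between vector groups are linear, as we are in characteristic zero. So their kernels and cokernels, formed separately for each $R$, are vector groups.

Second, let $1\to F'\to F\to F''\to1$ be a sequence of group-valued functors which is exact for each $R$. If $F'$ and $F''$ are algebraic groups, then so is $F$. Indeed, lifting the universal point of $F''$ gives $F\cong F'\times F''$ as set-valued functors. If $F$ is abelian and $F'$, $F''$ are vector groups, then $F$ is commutative and unipotent, hence a vector group.

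Let $\Omega_s=C^*(Y_s;\bQ)$, a functor from $\cC$ to the $\infty$-category of commutative differential graded algebras. Put $L_s=A_s^\vee[-n_s-1]$. The invariant $k_s$ corresponds to a map $L_s\to\Omega_{s-1}$ of diagrams of complexes. By the Eilenberg--Moore theorem, $\Omega_s$ is the derived pushout
\begin{equation}\label{eq:push}
\Omega_s\simeq\Omega_{s-1}\otimes_{\mathrm{Sym}(L_s)}\bQ.
\end{equation}
Let $\cM_s(R)$ be the space of maps $L_s\otimes R\to\Omega_{s-1}\otimes R$ of diagrams of complexes of $R$-modules. It is computed by \eqref{eq:bar} with coefficients in $A_s\otimes R$. By our finiteness assumptions,
\[\pi_i\cM_s(R)=U^{n_s+1-i}\otimes R,\qquad\text{where }U^m=H^m(Y_{s-1};A_s)\text{ is finite-dimensional.}\]

We now define, by induction on $s$ and naturally in $R$, grouplike monoids $\cG_s(R)$ acting on the diagram of $R$-algebras $\Omega_s\otimes R$. Let $\cG_0$ be trivial. The product $\cG_{s-1}(R)\times\Aut_R(A_s\otimes R)$ acts on $\cM_s(R)$, and we let $\cG_s(R)$ be the homotopy stabiliser of $k_s\otimes1$. It acts on $\Omega_s\otimes R$ by \eqref{eq:push}. By \eqref{eq:stab} and induction, $\cG_s(\bQ)\simeq\Aut(Y_s)$, compatibly with the actions on $\Omega_s$.

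We claim that $\pi_0\cG_s$ is an algebraic group, and that $\pi_i\cG_s$ is a vector group for $i\geq1$. Assume this for $s-1$. For $i\geq1$ there are natural exact sequences
\[\pi_{i+1}\cG_{s-1}(R)\to U^{n_s-i}\otimes R\to\pi_i\cG_s(R)\to\pi_i\cG_{s-1}(R)\to U^{n_s+1-i}\otimes R\]
of abelian groups, so the two facts show that $\pi_i\cG_s$ is a vector group. The long exact sequence ends in
\[\pi_1\cG_{s-1}(R)\lra U^{n_s}\otimes R\lra\pi_0\cG_s(R)\lra\mathbf H(R)\lra1,\]
where $\mathbf H(R)$ is the stabiliser of $[k_s]\otimes1\in U^{n_s+1}\otimes R$ in $\pi_0\cG_{s-1}(R)\times\Aut_R(A_s\otimes R)$. This product is an algebraic group, as its second factor is a closed subgroup of $\prod_c\GL(A_s(c))$. Its action on $U^{n_s+1}\otimes R$ is $R$-linear and natural in $R$, so it is a representation of that algebraic group. Hence $\mathbf H$ is a closed subgroup. Thus $\pi_0\cG_s$ is an extension of $\mathbf H$ by a vector group, which proves the claim.

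Put $\EE(Y)=\pi_0\cG_t$, where $Y=Y_t$. It acts $R$-linearly and naturally on $H^i(Y(c);\bQ)\otimes R$ and on $A_s(c)\otimes R$, which gives (a). The kernel in (b) is an iterated extension of subgroups of vector groups. Every step of the construction commutes with restriction along $u$, and a trivial layer does not change $\cG_s$. This gives (c).
\end{proof}

\section{Proof of Theorem \ref{thm:B} and Corollary \ref{cor:C}}

\subsection{Proof of Theorem \ref{thm:B}}

Put $V=(M\#P)^\circ$. Regard $M^\circ$ as lying in the interior of $V$, so that $W=V\setminus\inte M^\circ$ is $P$ with two open discs removed. Lemma \ref{lem:handles} applies to $M^\circ\subset V$, and $V$ satisfies \eqref{F}. Since $\widetilde H_*(V)=\widetilde H_*(M^\circ)\oplus\widetilde H_*(P^\circ)$, extension by the identity gives inclusions $G_M\subset G_V$ and $\GG_M\subset\GG_V$, and
\[\Tor_\partial(M^\circ)=\Diff_\partial(M^\circ)\cap\Tor_\partial(V).\]
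We consider presheaves on $\cD_k$ with $\Sigma=\partial V$. Define
\[F=E_V\hq\Tor_\partial(V),\qquad Y=(\tau_{\leq n}F)_\bQ,\qquad X=(\tau_{\leq n}E_W)_\bQ.\]
The group $G_V=\Diff_\partial(V)/\Tor_\partial(V)$ acts on $F$, and hence on $Y$.

\begin{lemma}\label{lem:Y}
The presheaf $Y$ satisfies the hypotheses of Theorem \ref{thm:SW}, and its $G_V$-action is given by a homomorphism of algebraic groups $\sigma\colon\GG_V\to\EE(Y)$.
\end{lemma}

\begin{proof}
Consider the fibration sequence
\[E_V(c)\lra E_V(c)\hq\Diff_\partial(V)\lra B\Diff_\partial(V).\]
The fundamental group $\Lambda$ of the total space acts on its long exact sequence. As the fibre is simple, $\Lambda$ acts on its homotopy groups through $\Gamma_V$. By Lemma \ref{lem:conf} and Theorem \ref{thm:pi}, we may apply Lemma \ref{lem:cover} to the total space, with $H=H_*(V)$. The relevant covering space is $F(c)$. So $F(c)$ is nilpotent with finitely tame layers, and the layers of $Y$ are finite-dimensional $gr$-algebraic representations of $G_V$.

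Let $\rho\colon G_V\to\EE(Y)(\bQ)$ be the action. By Lemma \ref{lem:kernel}, the group $\KK_\rho$ acts unipotently on the layers, so it is unipotent by Theorem \ref{thm:SW}(b). A faithful representation of $\GG_\rho$ is therefore a $gr$-algebraic representation of $G_V$. It is algebraic because $M\#P$ is rigid. So $\KK_\rho$ is trivial and $\GG_\rho\cong\GG_V$.
\end{proof}

Let $Z$ be the path component of $\Map(E_W,Y)\simeq\Map(X,Y)$ containing the map induced by the inclusion $W\subset V$. The subgroup $G_M$ preserves this component.

\begin{lemma}\label{lem:Z}
The space $Z$ is nilpotent, rational and $n$-truncated, with finite-dimensional layers. Given $i$, we can choose $k$ and $n$ so that there is a $G_M$-equivariant isomorphism $H^i(Z;\bQ)\cong H^i(B\Tor_\partial(M^\circ);\bQ)$.
\end{lemma}

\begin{proof}
By isotopy extension, $B\Tor_\partial(M^\circ)$ is $G_M$-equivariantly equivalent to the component of the inclusion in $\Emb_\Sigma(W,V)\hq\Tor_\partial(V)$. Since $c_\varnothing$ is initial and $E_W(c_\varnothing)\simeq*$, the space of maps from $E_W$ to the constant presheaf with value $B\Tor_\partial(V)$ is $B\Tor_\partial(V)$. Comparing fibres over this space gives
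\[\Map(E_W,E_V)\hq\Tor_\partial(V)\simeq\Map(E_W,F).\]
Let $Z'$ be the component of the inclusion in $\Map(E_W,\tau_{\leq n}F)$. By \eqref{eq:conv} and Lemma \ref{lem:finite}, the equivariant map $B\Tor_\partial(M^\circ)\to Z'$ is $(i+1)$-connected for suitable $k$ and $n$.

It remains to see that $Z'$ is nilpotent with finitely generated homotopy groups, and that $Z'\to Z$ is its rationalisation. Map $E_W$ into the tower of $\tau_{\leq n}F$, with layers $A_s$. Each resulting stage is a component of the fibre of a map from the previous stage to $\Map(E_W,K(A_s,n_s+1))$, so is nilpotent by induction. The homotopy groups of this last space are the groups $H^*(E_W;A_s)$. By \eqref{eq:bar} they are finitely generated, with rationalisations $H^*(E_W;A_s\otimes\bQ)$. The claim follows by induction from the five lemma and the exactness of rationalisation of nilpotent groups \cite[Chapter I]{HMR}.
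\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix $i$, and choose $k$ and $n$ as in Lemma \ref{lem:Z}. Regard
\[D=\Big(Y\xleftarrow{\ \mathrm{ev}\ }Z\times X\xrightarrow{\ \mathrm{pr}\ }X\Big)\]
as a presheaf on the product of $\cD_k$ with a three-element poset. It satisfies the hypotheses of Theorem \ref{thm:SW}, by Lemmas \ref{lem:Y} and \ref{lem:Z}, and Lemma \ref{lem:conf} applied to the simply-connected manifold $W$. The group $G_M$ acts on $D$, trivially on $X$, which gives $\rho\colon G_M\to\EE(D)(\bQ)$. Form $\KK_\rho\subset\GG_\rho\subset\GG_M\times\EE(D)$.

The space $Z\simeq(Z\times X)(c_\varnothing)$ is one of the values of $D$. So $H^i(Z;\bQ)$ is a representation of $\GG_\rho$, and by Lemma \ref{lem:kernel} we must show that $\KK_\rho$ acts trivially on it.

By Theorem \ref{thm:SW}(c) there are restriction homomorphisms from $\GG_\rho$ to $\EE(Y)$ and $\EE(X)$. On the dense subgroup $G_M$, the first agrees with $\GG_\rho\to\GG_M\xrightarrow{\sigma}\EE(Y)$ and the second is trivial. Both are therefore trivial on $\KK_\rho$. So an element of $\KK_\rho(\bQ)$ is an automorphism of $D$ whose components on $Y$ and $X$ are homotopic to the identity. Its component $b$ on $Z\times X$ satisfies
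\[\mathrm{pr}\circ b\simeq\mathrm{pr},\qquad\mathrm{ev}\circ b\simeq\mathrm{ev}.\]
A map from $Z\times X$ to the constant presheaf $Z$ is determined by its value on $c_\varnothing$. With the first relation this gives $b\simeq f\times\mathrm{id}_X$, where $f=b(c_\varnothing)\colon Z\to Z$. The adjoint of the second relation says that $f$ becomes homotopic to the identity after composing with the inclusion $Z\subset\Map(X,Y)$. This is the inclusion of a path component, so $f\simeq\mathrm{id}$. Thus $\KK_\rho(\bQ)$ acts trivially on $H^i(Z;\bQ)$.

Finally, by Theorem \ref{thm:A} and Lemma \ref{lem:kernel}, the image of $\KK_\rho$ in $\GL(H^i(Z;\bQ))$ is unipotent, and hence connected. It is therefore the image of the identity component of $\KK_\rho$, in which the rational points are Zariski dense \cite[Corollary 18.3]{Bo}. So this image is trivial.
\end{proof}

\subsection{Proof of Corollary \ref{cor:C}}

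Let $M'$ be closed and simply-connected, of dimension at least $6$. Sullivan showed that the image of $\Gamma_{M'}$ in the algebraic group $\pi_0\Aut(M'_\bQ)$ is an arithmetic subgroup of the stabiliser of the fundamental class and the rational Pontryagin classes \cite[Theorems 10.3 and 13.3]{Su}. If $M'$ is formal, then every automorphism of its cohomology algebra is realised on $M'_\bQ$ \cite[Theorem 12.7]{Su}. Surjections of algebraic groups preserve arithmeticity \cite{BoD}. So for formal $M'$, the group $G_{M'}$ maps with finite kernel onto an arithmetic subgroup of the group $\mathbf S$ of automorphisms of the algebra $H^*(M';\bQ)$ fixing the fundamental and Pontryagin classes.

Each $M$ in Corollary \ref{cor:C} satisfies \eqref{F}, and is formal. In case (i) formality follows from \cite{Mi}, and in case (iii) from \cite{DGMS}. Connected sums of simply-connected formal manifolds are formal \cite[Chapter 3]{FOT}, which covers case (ii) and the manifolds $M'=M\#P$ below. It remains to choose $P$ so that Proposition \ref{prop:rigid} applies to $G_{M'}$.

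In cases (i) and (ii), all products of rational classes of positive degree vanish below degree $d$. In case (i) this holds because a non-zero such product would, by duality, give a non-zero triple product, forcing $d\geq3c+3$. Let $P$ be the connected sum of five copies of $S^k\times S^{d-k}$ for each $3\leq k\leq d/2$. Each degree contains at most one Pontryagin class. So $\mathbf S$ is the product of the following groups.
\begin{enumerate}[\indent (a)]
\item For each $3\leq k<d/2$, the stabiliser in $\GL(H^k)$ of at most one vector and at most one covector. As $\dim H^k\geq5$, its reductive quotient is $\GL_m$ with $m\geq3$.
\item If $d$ is even, the stabiliser of at most one vector in the isometry group of the intersection form, which has Witt index at least $5$. Its reductive quotient is the symplectic or orthogonal group of a form of Witt index at least $4$.
\end{enumerate}
An arithmetic subgroup of $\mathbf S$ meets the unipotent radical in a dense subgroup, and has determinant $\pm1$ on each $\GL_m$. By Borel's density theorem \cite{BoD}, the identity component of the reductive quotient of $\GG_{M'}$ is a product of groups $\mathbf{SL}_m$ with $m\geq3$ and possibly one symplectic or special orthogonal group as in (b). These are almost simple, of real rank at least $2$.

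In case (iii) write $d=2n$ and take $P=W_5$. Then $H^*(M';\bQ)$ is the sum of the span of the powers of the hyperplane class $h$ and the annihilator $H'\subset H^n$ of $h$. The Pontryagin classes are multiples of powers of $h$, and elements of $\mathbf S$ send $h$ to $\pm h$. So the identity component of $\mathbf S$ is the symplectic or special orthogonal group of $H'$, which has Witt index at least $5$. By Borel's density theorem, it is also the identity component of $\GG_{M'}$.

In all cases $M\#P$ is rigid by Proposition \ref{prop:rigid}, and Theorem \ref{thm:B} applies.\qed

\end{document}
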